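\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\W}{{\rm W}_2}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{\bf Flattening and Self-Similar Spreading of Hele-Shaw Drops of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behavior of a drop that spreads along the wall of a Hele-Shaw cell under surface tension and complete wetting. This is the free boundary problem from which the thin film equation $h_t=-(hh_{xxx})_x$ is derived, and we make no lubrication approximation. The initial drop is any bounded set of finite perimeter, and it may overturn, enclose bubbles and pinch off. We use the Wasserstein minimizing movement scheme, deleting satellite drops when they lose contact with the wall. Unless all of the fluid is lost in this way, what remains converges after rescaling to the Smyth-Hill profile at the rate $t^{-1/5}$, which is optimal. The main step is a rigidity theorem: a fluid region attached to the wall, of any shape and topology, is the subgraph of a function of small slope as soon as its pressure gradient is small in $L^1$.
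\end{abstract}

\centerline{Key words: Hele-Shaw flow, thin film equation, Wasserstein distance, flat flow}
\centerline{Mathematics Subject Classification Numbers: 35B40, 35R35, 49Q20, 76D27}

\section{Introduction}

\subsection{The free boundary problem and its Lyapunov functional}

A viscous drop that rests against the wall of a Hele-Shaw cell occupies a region $F(t)$ of the half plane $\HH=\{(x,z):z>0\}$. Its velocity is $V=-\nabla p$, where
\begin{equation}\label{HS}
\Delta p=0\ \text{ in }F,\qquad p=\kappa\ \text{ on }\partial F\cap\HH,\qquad \partial_zp=0\ \text{ on }\partial F\cap\partial\HH .
\end{equation}
Here $\kappa$ is the curvature, positive for a disc. The free boundary moves with the fluid. In the regime of complete wetting it meets the wall at angle zero.

The surface energy is the length of the free boundary minus the wetted length. In terms of the outer normal $\nu=(\nu_1,\nu_2)$ it is
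$$\cE(F)=\int_{\partial^*F\cap\HH}(1-\nu_2)\dd s ,\qquad\text{and formally}\qquad \frac{{\rm d}}{{\rm d}t}\cE=-D,\quad D:=\int_F|\nabla p|^2 .$$
This functional is lower semicontinuous under $L^1$ convergence. It bounds the perimeter in each vertical strip, since the integral of $\nu_2$ there is at most the width of the strip.

If $F=\{0<z<h(x)\}$ and $h$ has small slope, the lubrication approximation replaces (\ref{HS}) by the thin film equation
\begin{equation}\label{TF}
h_t=-(hh_{xxx})_x .
\end{equation}
This equation has the self-similar solutions $L^{-1}U_M(x/L)$ of Smyth and Hill \cite{SH}, where
$$L=L(t)=(1+5t)^{1/5},\qquad U_M(x)=\tfrac1{24}(R^2-x^2)_+^2,\qquad M=\int U_M=\tfrac2{45}R^5 .$$
Carrillo and Toscani \cite{CT} proved that they attract strong solutions of (\ref{TF}) in $L^1$. Convergence in $H^1$ was obtained in \cite{CU1}, with the optimal rate by Matthes, McCann and Savar\'e \cite{MMS}, and in weighted norms by Carlen and Ulusoy \cite{CU}. We ask whether the drop itself, started from an arbitrary shape, behaves in the way these results predict.

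For a set $F\subset\HH$ of finite area, the {\em thickness} $h(x)$ is the length of the vertical section at $x$. Given a scale $L\ge1$, put
$$F^L=\{(x/L,Lz):(x,z)\in F\},\qquad v(x)=Lh(Lx),\qquad m(F)=\frac12\int_Fx^2 .$$
The set $F^L$ has the same area as $F$, and its thickness is $v$. Our Lyapunov functional is
$$\Phi_L[F]=E+\alpha,\qquad\text{where}\qquad E=L^3\cE(F),\quad \alpha=L^{-2}m(F).$$
It is to be compared with $\Phi^*(M)=\frac12\int\big((U_M')^2+x^2U_M\big)=R^7/189$.

\begin{lm}\label{cal}
Let $\gamma(n)=1-\sqrt{1-n^2}$. If $n:\R\to[-1,1]$ is Lipschitz with compact support, then
$$\cE(F)\ge-\int_\R\big(n'h+\gamma(n)\big)\dd x .$$
Equality holds if $F$ is the subgraph of a compactly supported $h\in C^{1,1}$ and $n=h'/\sqrt{1+h'^2}$.
\end{lm}

\pf The vector $(-n,1-\gamma(n))$ has unit length, so $1-\nu_2\ge-n\nu_1-\gamma(n)\nu_2$, with equality when this vector is $\nu$. By the divergence theorem, $\int n\nu_1\dd s=\int n'h\dd x$, and $\int\gamma(n)\nu_2\dd s$ is the integral of $\gamma(n)$ over the wetted part of the wall. \qed
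\medskip

The next lemma extends the coercivity estimate of \cite{CU} from functions to arbitrary sets.

\begin{lm}\label{good}
Let $0<M_1\le M_2$ and $K>0$. There are $L_0$ and $C$ with the following property. Suppose that $M=|F|\in[M_1,M_2]$, $L\ge L_0$ and $\Phi_L[F]\le\Phi^*(M)+KL^{-2}$. Then, with $U=U_M$,
\begin{equation}\label{close}
\big|F^L\triangle\{0<z<U\}\big|+\|v-U\|_\infty+\int(1+x^2)|v-U|+\Big|E-\frac12\int U'^2\Big|\le\frac CL .
\end{equation}
If $h$ is $1$-Lipschitz, then also $\|v'-U'\|_2\le C/L$.
\end{lm}

\pf Put $\eps=L^{-2}$, and let $L$ be so large that $\eps|U'|\le\frac12$. Let $\psi$ be Lipschitz with compact support and $\eps|\psi|\le\frac12$. Apply Lemma~\ref{cal} with $n(Lx)=\eps(U'+\psi)(x)$. Since $\gamma(n)\le\frac12(n^2+n^4)$,
$$E\ge-\int(U''+\psi')v-\frac12\int(U'+\psi)^2-\int\psi^2-C\eps^2 .$$
Now $\frac12x^2-U''=\frac16R^2$ for $|x|<R$, and $v$ and $U$ have equal mass. Adding $\alpha$ therefore gives
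\begin{equation}\label{coer}
\Phi_L[F]-\Phi^*(M)+C\eps^2\ge\frac13\int_{|x|>R}x^2v-\int\psi'(v-U)-\frac32\int\psi^2 .
\end{equation}
The left side is at most $CL^{-2}$.

Taking $\psi=0$ shows that $\int_{|x|>R}x^2v$ and $|\Phi_L[F]-\Phi^*(M)|$ are $O(L^{-2})$. Hence the mean of $v-U$ is $O(L^{-2})$ on $(-R,R)$ and on each translate of this interval by a multiple of $2R$. Taking $|\psi|\le1/L$, supported in one of these intervals, shows that the variation of $v-U$ there is at most $C/L$. This bounds the second and third terms in (\ref{close}), and then the fourth, since $E=\Phi_L[F]-\alpha$.

The set of $x$ at which the section of $F$ is not $(0,h(x))$ has measure at most $\int_{\{\nu_2<0\}}|\nu_2|\dd s\le\cE(F)$. So $F$ differs from the subgraph of $h$ by area at most $2\|h\|_\infty\cE(F)\le CL^{-4}$, which bounds the first term. For the last assertion, let $\psi$ approximate $\frac16(v-U)'$ in (\ref{coer}). \qed

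\subsection{Dissipation and the convergence of the energy}

Define the rescaled dissipation and the rescaled growth rate of the second moment by
$$\cD=L^8D,\qquad N=L^3\int_FxV_1 .$$
Since $L'=L^{-4}$, a smooth solution of (\ref{HS}) satisfies
\begin{equation}\label{formal}
L^5\frac{{\rm d}}{{\rm d}t}\Phi_L[F(t)]=-\cD+N+3E-2\alpha .
\end{equation}
For the thin film equation, the corresponding quantities obey
\begin{equation}\label{two}
N=3E\qquad\text{and}\qquad\cD-2N+2\alpha\ge2(\Phi_L-\Phi^*) .
\end{equation}
The identity is the second moment relation on which \cite{CU1,CU} rest, and the inequality is the one behind the rate in \cite{MMS}. Together they give $\Phi_L-\Phi^*=O(L^{-2})$.

For (\ref{HS}), both statements in (\ref{two}) fail: a disc has positive energy and does not move. One must also exclude configurations that are attached to the wall and almost stationary. Candidates include a disc joined to the wall by a thin neck, and a foam of thin filaments.

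Earlier work connects (\ref{HS}) with (\ref{TF}) in the thin regime. Giacomelli and Otto proved that one step of the variational scheme for (\ref{HS}) converges to one step of the scheme for (\ref{TF}) \cite{GO1}. They then justified the lubrication approximation for thin drops bounded by a graph \cite{GO2}. Kn\"upfer and Masmoudi \cite{KM} proved well-posedness and the lubrication limit for a non-zero contact angle. We know of no earlier result on the long-time behavior of (\ref{HS}) for general initial shapes.

\subsection{Small dissipation forces a flat film}

It is convenient to join the fluid to the solid. For $F\subset\HH$, let $G$ be the interior of $\overline F\cup\{z\le0\}$. The contact angle is zero when $\partial G$ is $C^1$.

\begin{defi}\label{adm}
A pair $(F,p)$ is {\em admissible} if the following hold.
\begin{itemize}
\item $F=G\cap\HH$ is bounded, $G$ is connected, and $G$ is a domain of class $C^{1,1}$.
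\item $p$ is Lipschitz on the closure of each component of $F$, and $\nabla p\in L^2(F)$.
\item $p=\kappa$ on the free boundary $\Sigma=\partial G\cap\HH$.
\end{itemize}
\end{defi}

Overhangs and bubbles are allowed, and $p$ need not be harmonic. Connectedness of $G$ excludes only detached drops.

\begin{thm}\label{flat}
There is an absolute constant $\delta_0\in(0,\frac1{144}]$ with the following property. If $(F,p)$ is admissible and
$$\int_F|\nabla p|\le\delta,\qquad 0<\delta\le\delta_0,$$
then $F=\{0<z<h(x)\}$ for a compactly supported $h\in C^{1,1}(\R)$ with $\|h'\|_\infty\le3\sqrt\delta$.
\end{thm}

The hypothesis is scale invariant, and no bound on the energy is assumed. The proof considers the vertical force carried by each horizontal chord of the fluid. The forces at a given height add up to almost zero, and we show that the chords can pull but can hardly push. Each chord is therefore almost free of force, and this prevents the boundary from steepening.

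The estimate on pushing is a one-dimensional version, for variable pressure, of the normal ray argument in Montiel and Ros' proof of Alexandrov's theorem \cite{MR}. The use of a quantitative Alexandrov theorem to find the limit of a flat flow comes from Julin, Morini, Ponsiglione and Spadaro \cite{JMPS}, whose flows converge to stationary unions of discs.

\subsection{Flat flows and their asymptotics}

Solutions of (\ref{HS}) must be expected to change topology, so we use minimizing movements. The problem is the gradient flow of $\cE$ for the Wasserstein distance $\W$ between sets of equal area \cite{O,GO1,CL}.

Fix $\tau\in(0,1]$ and a bounded set $F_0\subset\HH$ of finite perimeter. Given $F_{k-1}$, choose any
\begin{equation}\label{jko}
\widehat F_k\in\operatorname{argmin}\Big\{\cE(\Omega)+\frac1{2\tau}\W^2(\Omega,F_{k-1})\ :\ \Omega\subset\HH,\ |\Omega|=|F_{k-1}|\Big\}.
\end{equation}
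By Lemma~\ref{step} below, $\widehat F_k$ is a regular open set. Let $F_k$ be its {\em attached part}, the union of those components whose closures meet the wall.

\begin{defi}
Put $F^\tau(t)=F_k$ for $(k-1)\tau<t\le k\tau$. A {\em flat flow} from $F_0$ is a family $F(t)$ such that, along some sequence $\tau\to0$, $F^\tau(t)\to F(t)$ in $L^1$ for every $t>0$.
\end{defi}

The minimization in (\ref{jko}) is over all sets. The only departure from the usual scheme is that detached drops are deleted. Such a drop exerts no force on the remaining fluid, so what is neglected is a later collision with it.

\begin{thm}\label{exist}
Every bounded set $F_0\subset\HH$ of finite perimeter is the initial datum of a flat flow. Every flat flow from $F_0$ has the following properties, with $C$ depending only on $F_0$.
\begin{itemize}
\item[(i)] The area $M(t)=|F(t)|$ is non-increasing, and its limit satisfies $M_\infty\ge|F_0|-\cE(F_0)^2/4\pi$. Moreover
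$$\cE(F(t))\le C(1+t)^{-3/5},\qquad M(t)-M_\infty\le C(1+t)^{-6/5}.$$
\item[(ii)] Let $0<\eta\le1$ and $T\ge1$. For all $t\ge T$ outside a set of measure at most $C\eta^{-4}T^{-3/5}$, $F(t)$ is the subgraph of an $\eta$-Lipschitz function that meets the wall at angle zero.
\end{itemize}
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Let $F(t)$ be any flat flow from a bounded set $F_0\subset\HH$ of finite perimeter, and suppose that $M_\infty>0$. Let $U=U_{M_\infty}$, let $L=(1+5t)^{1/5}$, and let $v$ be the thickness of $F(t)^L$. There are $T_0$ and $C$, depending only on $F_0$ and $M_\infty$, such that for all $t\ge T_0$,
$$\big|F(t)^L\triangle\{0<z<U\}\big|+\|v-U\|_\infty+\int(1+x^2)|v-U|\dd x\le Ct^{-1/5}$$
and
$$\Big|L^3\cE(F(t))-\frac12\int U'^2\dd x\Big|\le Ct^{-1/5}.$$
At the times $t\ge T_0$ described in Theorem~\ref{exist}(ii) one also has
$$\int(1+x^2)|v-U|^2\dd x+\int|v'-U'|^2\dd x\le Ct^{-2/5}.$$
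\end{thm}

By Theorem~\ref{exist}(i), $M_\infty>0$ whenever $\cE(F_0)$ is less than the perimeter of a disc of area $|F_0|$. The last estimate is in the norm of \cite{CU}, at the rate that \cite{MMS} obtains for (\ref{TF}).

The exponent $1/5$ cannot be improved. Translating a flat flow by $x_0\neq0$ gives another flat flow, and it shifts $v$ by $x_0/L$. So the two cannot both approach $U$ at a rate $o(1/L)$.

We do not prove that flat flows are unique, or that they are classical solutions. We also leave open the case in which detached drops are kept and may be reabsorbed.

\section{Mass transportation and the Hele-Shaw problem}

We recall what we need from \cite{V,AGS}. Let $\Omega$ and $F$ have equal area and finite second moments, with $F$ bounded. By Brenier's theorem,
$$\W^2(\Omega,F)=\int_\Omega|X-T(X)|^2\dd X,$$
where $T(X)=X-\nabla\varphi(X)$ pushes Lebesgue measure on $\Omega$ to Lebesgue measure on $F$, and $\varphi$ is locally Lipschitz on $\R^2$. If $|\Omega'|=|\Omega|$, we may keep this map on $\Omega\cap\Omega'$ and couple the remaining mass arbitrarily. This gives
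\begin{equation}\label{recouple}
\W^2(\Omega',F)\le\W^2(\Omega,F)-\int_{\Omega\setminus\Omega'}|X-T|^2+|\Omega'\setminus\Omega|\sup_{X\in\Omega'\setminus\Omega,\ Z\in F}|X-Z|^2 .
\end{equation}

\begin{lm}\label{step}
Let $F\subset\HH$ be bounded with $\cE(F)<\infty$, and let $r>0$. The functional $\cE(\Omega)+\frac1{2r}\W^2(\Omega,F)$ has a minimizer among subsets of $\HH$ of area $|F|$. Every minimizer is, up to a null set, a disjoint union $\Omega=F'\cup B$, where
\begin{itemize}
\item[(i)] $B$ is a finite union of $C^{1,1}$ domains compactly contained in $\HH$, and $\cE(\Omega)=\cE(F')+P(B)$, where $P$ denotes the perimeter;
\item[(ii)] there is $p$ such that $(F',p)$ is admissible and $-\nabla p=(X-T(X))/r$ in $F'$.
\end{itemize}
\end{lm}

\pf We may assume $|F|>0$. A minimizing sequence has bounded second moments and locally bounded perimeter, so a minimizer $\Omega$ exists by lower semicontinuity.

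We shall use volume-fixing variations \cite[Section 17.5]{Ma}. Inside any fixed ball that meets $\partial^*\Omega$ and is compactly contained in $\HH$, one can change the area by any small amount $a$. The change in perimeter and the area of the symmetric difference are at most $C|a|$.

{\em Boundedness.} Let $b_0\ge0$ be smooth with compact support and equal to $1$ on $[-1,1]$. For large $\varrho$, let $\Omega_b$ be the subgraph of $b(x)=\varrho\, b_0(x/\varrho)$, so that $|b''|\le1$. Put $a=|\Omega\setminus\Omega_b|$, which tends to $0$ as $\varrho\to\infty$. Lemma~\ref{cal} gives $\cE(\Omega\cup\Omega_b)\ge\cE(\Omega_b)-a$. Since
$$\cE(\Omega\cap\Omega_b)+\cE(\Omega\cup\Omega_b)\le\cE(\Omega)+\cE(\Omega_b),$$
we get $\cE(\Omega\cap\Omega_b)\le\cE(\Omega)+a$. Now restore the area of $\Omega\cap\Omega_b$ inside a fixed ball. By (\ref{recouple}), the functional has changed by at most $Ca-(\varrho-C)^2a/2r$. So $a=0$ for large $\varrho$.

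{\em Regularity.} Let $G=\Omega\cup\{z\le0\}$. Consider a modification $G'$ of $G$ inside a small ball. Adding $\{z\le0\}$ to $G'$ does not increase its perimeter in the ball, because a half plane minimizes perimeter. If $G'$ contains $\{z\le0\}$, the change in $\cE$ equals the change in perimeter. Restore the area in one of two fixed disjoint balls and use (\ref{recouple}). We find that the perimeter of $G$ in the ball exceeds that of $G'$ by at most $C|G\triangle G'|$.

In the plane, a set with this property has a $C^1$ boundary \cite[Theorems 21.8 and 28.1]{Ma}. Its distributional curvature is bounded by $C$, so the boundary is $C^{1,1}$. It coincides with the wall outside a compact set, and so it has finitely many components. Let $F'$ be the part in $\HH$ of the unbounded component of $G$, and let $B$ be the union of the other components. This proves (i).

{\em The Euler-Lagrange equation.} Let $\xi\in C_c^\infty(\HH;\R^2)$ be divergence free near $\overline\Omega$. Deform $\Omega$ by the flow of $\xi$, and carry the transport plan along. Minimality, for both signs of the flow parameter, gives
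$$0=\int_{\partial\Omega}\kappa\,\xi\cdot\nu\dd s+\frac1r\int_\Omega\nabla\varphi\cdot\xi=\int_{\partial\Omega}(\kappa+\varphi/r)\,\xi\cdot\nu\dd s .$$
Fields supported near one point show that $\kappa+\varphi/r$ is locally constant on the free boundary. Two boundary arcs of the same component of $\Omega$ can be joined by a thin tube in that component. A field of unit flux along the tube, with its source and sink in the air, shows that the two constants agree. If $c$ is this constant, put $p=c-\varphi/r$ on the component. \qed
\medskip

Minimality in (\ref{jko}) recovers only half of the dissipation, and (\ref{formal}) requires all of it. The other half comes from De Giorgi's variational interpolation. For $0<r\le\tau$, let $\Omega_r$ be a minimizer in (\ref{jko}) with $\tau$ replaced by $r$, and take $\Omega_\tau=\widehat F_k$. By \cite[Lemma 3.1.2 and Theorem 3.1.4]{AGS}, $\W(\Omega_r,F_{k-1})$ is non-decreasing in $r$, and
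\begin{equation}\label{dg}
\cE(\widehat F_k)+\frac{\W^2(\widehat F_k,F_{k-1})}{2\tau}+\int_0^\tau\frac{\W^2(\Omega_r,F_{k-1})}{2r^2}\dd r\le\cE(F_{k-1}).
\end{equation}

\section{Force balance and flatness}

In this section we prove Theorem~\ref{flat}. The pair $(F,p)$ is admissible, $\int_F|\nabla p|\le\delta$, and all constants are absolute.

Parametrize the components of $\partial G$ by arc length, with $G$ on the right. Write the unit tangent as $e=(\cos\theta,\sin\theta)$. Then $\nu=(-\sin\theta,\cos\theta)$ and $\kappa=-{\rm d}\theta/{\rm d}s$. The curve $\Sigma$ is $C^2$, since $\kappa=p$ is continuous on it.

For $X\in G$ let $\rho(X)={\rm dist}(X,\partial G)$. If $X\in F$, every nearest point $y$ lies in $\Sigma$. Indeed $X=y-\rho\nu(y)$, and $\nu=(0,1)$ at the points of $\partial G$ on the wall. So $F$ is covered by the {\em rays}
$$\ell_y=\{y-t\nu(y):\ t>0,\ \rho(y-t\nu(y))=t\}\cap F,\qquad y\in\Sigma .$$
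Each ray is a segment issuing from $y$, and $\kappa(y)t\le1$ along it. The map $(y,t)\mapsto y-t\nu(y)$ has Jacobian $1-\kappa t$.

We smooth the pressure on the scale $\rho$. Let $Q$ be the triangle $\{|x|<z<\frac14\}$, and for $X\in F$ let $Q_X=X+\rho(X)Q$. Then $Q_X\subset F$. Define $q(X)$ to be the average of $p$ over $Q_X$.

\begin{lm}\label{whit}
The function $q$ is locally Lipschitz in $F$, and it has the following properties.
\begin{itemize}
\item[(i)] $|\nabla q|\le C\delta/\rho^2$.
\item[(ii)] The integral of $|p-q|+\rho|\partial_xq|$ over the intersection of $F$ with any horizontal line is at most $C\delta$.
\item[(iii)] There is $\omega:\Sigma\to[0,\infty)$ with $\int_\Sigma\omega\dd s\le C\delta$ and $|q(X)-\kappa(y)|\le\omega(y)$ for all $X\in\ell_y$.
\end{itemize}
\end{lm}

\pf Since $\rho$ is $1$-Lipschitz, the local Lipschitz constant of $q$ at $X$ is at most
$$j(X):=C\rho(X)^{-2}\int_{Q_X}|\nabla p| .$$
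This gives (i). Note also that
\begin{equation}\label{comp}
Z\in Q_X\quad\Longrightarrow\quad\tfrac23\rho(Z)\le\rho(X)\le2\rho(Z)\quad\text{and}\quad|X-Z|\le\rho(Z).
\end{equation}
By (\ref{comp}) and Fubini's theorem, the integral of $\rho j$ along a line is at most $C\delta$. Next, by \cite[Lemma 7.16]{GT},
$$|p(X)-q(X)|\le C\int_{Q_X}\frac{|\nabla p(Z)|}{|X-Z|}\dd Z .$$
Suppose $Z$ is at height $a$ above the horizontal line. The points $X$ on the line with $Z\in Q_X$ lie in an interval of length $2a$, and they satisfy $|X-Z|\ge a$. Fubini's theorem now gives (ii).

For (iii), put $\omega(y)=\int_{\ell_y}j\dd t$. The pointwise bound holds because $q(X)\to p(y)=\kappa(y)$ as $X\to y$.

To bound the integral, fix $Z\in F$ and write $a=\rho(Z)$. Suppose that $Z\in Q_X$ with $X=y-t\nu\in\ell_y$. Then $\frac23a\le t\le2a$ and $|y-Z|\le3a$. Let $S$ be the set of all such $y$. The segments $\{y-t\nu:0<t<a/3\}$ with $y\in S$ are disjoint and lie within distance $4a$ of $Z$. The Jacobian $1-\kappa t$ is at least $\frac12$ on them, since $\kappa\le3/(2a)$. Comparing areas, the length of $S$ is at most $Ca$. Therefore
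$$\int_\Sigma\omega\dd s\le C\int_F|\nabla p(Z)|\cdot\rho(Z)\cdot\frac1{\rho(Z)}\dd Z\le C\delta.\qquad\qed$$

If the pressure were constant, the inequality $\kappa t\le1$ would say that $\lambda:=q\rho$ is at most $1$. We need to control the amount by which this can fail.

\begin{lm}\label{over}
Let $\delta$ be sufficiently small. To each $X\in F$ with $\lambda(X)>1$ one can assign a set $\Sigma_X\subset\Sigma$, and to each $y\in\Sigma$ a number $t_y>0$, so that
\begin{equation}\label{overs}
\lambda(X)-1\le C\int_{\Sigma_X}\omega\dd s
\end{equation}
and
\begin{equation}\label{overl}
y\in\Sigma_X\quad\Longrightarrow\quad t_y/5\le\rho(X)\le5t_y\quad\text{and}\quad|X-y|\le5t_y .
\end{equation}
\end{lm}

\pf Put $\mu=\min\{\lambda(X)-1,1\}$ and $a=\rho(X)$. Let $A$ be the part in $\HH$ of the disc with center $X$ and radius $\mu a/10$. On $A$ we have $\rho\ge(1-\mu/10)a$, and $q\ge(1+\mu/2)/a$ by Lemma~\ref{whit}(i). So $\lambda>1$ on $A$.

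Let $\Sigma_X$ be the set of $y$ whose ray meets $A$. At a point $y-t\nu$ of $\ell_y\cap A$,
$$1-\kappa t<t(q-\kappa)\le2a\,\omega(y).$$
The rays cover $A$, and each meets $A$ in length at most $\mu a/5$. Hence
$$\frac\pi2\Big(\frac{\mu a}{10}\Big)^2\le|A|\le\frac{2\mu a^2}5\int_{\Sigma_X}\omega\dd s .$$
Thus $\mu\le C\int_{\Sigma_X}\omega\dd s\le C\delta$. For small $\delta$ this shows that $\lambda<2$ everywhere, and (\ref{overs}) follows.

Now consider two points of one ray, with parameters $t_1<t_2$, and suppose $\lambda>1$ at the first. By Lemma~\ref{whit}(i), $q\ge1/(2t_1)$ at the second. Since $\lambda<2$ there, $t_2\le4t_1$. So we may take for $t_y$ the parameter of any point of $\ell_y$ at which $\lambda>1$, and $t_y=1$ if there is none. Then (\ref{overl}) holds. \qed
\medskip

By Sard's theorem, the line $\{z=z_0\}$ is transversal to $\partial G$ for almost every $z_0>0$. It then meets $F$ in finitely many {\em chords} $I=(a,b)\times\{z_0\}$. We have $\sin\theta>0$ at the left end of a chord and $\sin\theta<0$ at the right end. The vertical force transmitted through $I$ is
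$$f(I)=\sin\theta(a)-\sin\theta(b)-\int_Ip\dd x .$$

\begin{lm}\label{force}
If $\delta$ is sufficiently small, every chord of a transversal line satisfies $f(I)\le C_1\delta$.
\end{lm}

\pf Apply the divergence theorem on $F\cap\{z>z_0\}$. Since $p\nu_2=-\frac{{\rm d}}{{\rm d}s}\sin\theta$ on $\Sigma$,
\begin{equation}\label{total}
\sum_If(I)=\int_{F\cap\{z>z_0\}}\partial_zp\le\delta .
\end{equation}
It is therefore enough to prove that
\begin{equation}\label{push}
\sum_I\max\{-f(I),0\}\le C\delta .
\end{equation}

Let $u(x)$ be the distance from $X=(x,z_0)$ to $\partial G$. The function $\frac12(x^2-u^2)$ is a supremum of affine functions of $x$. So its derivative
$$\sigma=x-uu'$$
is non-decreasing on $\R$, and $|\sigma(x\pm)-x|\le u(x)$. At a continuity point of $\sigma$, every nearest point $y$ has abscissa $\sigma(x)$. If that point belongs to a chord, then also $u'(x)=\sin\theta(y)$. In particular $u'$ tends to $\sin\theta(a)$ and $\sin\theta(b)$ at the ends of a chord.

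We claim that at each point of a chord where $\sigma$ is differentiable, some nearest point $y$ satisfies
\begin{equation}\label{jac}
1-u'^2\le(1-\kappa(y)u)\,\sigma' .
\end{equation}
Choose continuity points $x_i\to x$, $x_i\ne x$, with nearest points $y_i$ converging to a nearest point $y$ of $X$. If $\cos\theta(y)=0$, the left side of (\ref{jac}) vanishes and the right side is non-negative. Otherwise the abscissa is a coordinate on $\Sigma$ near $y$. Differentiating the relation $(X_i-y_i)\cdot e(y_i)=0$ along the sequence gives $\cos\theta=(1-\kappa u)\sigma'/\cos\theta$, which is (\ref{jac}) with equality.

On a chord, $u'$ has locally bounded variation, and $u\dd u'=(1-u'^2)\dd x-{\rm d}\sigma$ as measures. Consequently
$${\rm d}\big[(1-qu)u'\big]+q\dd x=\frac{(1-u'^2)\dd x-(1-\lambda)\dd\sigma}u-uu'\,\partial_xq\dd x .$$
By (\ref{jac}), the absolutely continuous part of the fraction has density at most $(q-\kappa(y))\sigma'\le\omega(y)\sigma'$. Its singular part is at most $u^{-1}(\lambda-1)_+\dd\sigma$.

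Let $\overline\omega(\xi)$ be the sum of $\omega$ over the points of $\Sigma$ with abscissa $\xi$. Integrating over $I$, we obtain
\begin{equation}\label{chord}
-f(I)\le\int_I\big(|p-q|+u|\partial_xq|\big)\dd x+\int_I\overline\omega(\sigma)\,\sigma'\dd x+\int_I\frac{(\lambda-1)_+}u\dd\sigma .
\end{equation}
We sum the three non-negative terms on the right over all chords of the line.

The first sum is at most $C\delta$ by Lemma~\ref{whit}(ii). Since $\sigma$ is monotone on the whole line, the second is at most
$$\int_\R\overline\omega\dd\xi=\int_\Sigma\omega|\cos\theta|\dd s\le C\delta .$$
By (\ref{overs}) and Fubini's theorem, the third is at most
$$C\int_\Sigma\omega(y)\Big(\int_{\{x:\,y\in\Sigma_X\}}\frac{{\rm d}\sigma}u\Big)\dd s(y).$$
By (\ref{overl}), on the inner domain of integration $u\ge t_y/5$, and $\sigma(x\pm)$ lies within $10t_y$ of the abscissa of $y$. So the inner integral is at most $100$, and the third sum is at most $C\delta$ as well. This proves (\ref{push}). \qed
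\medskip

\noindent{\bf Proof of Theorem~\ref{flat}:} Choose $\delta_0$ so small that for $0<\delta\le\delta_0$ the lemmas above apply and
$$\sin\sqrt\delta>C_1\delta,\qquad\cos\sqrt\delta-\cos2\sqrt\delta>\delta .$$
Suppose that along some arc of $\partial G$ the angle $\theta$, taken modulo $2\pi$, passes from $\sqrt\delta$ to $2\sqrt\delta$ while staying between these values. The height is strictly increasing on this arc.

At almost every height, the point of the arc is the left end of a chord $I$. By Lemma~\ref{force}, $\int_Ip\dd x\ge\sin\sqrt\delta-C_1\delta>0$. So $p$ is positive somewhere on $I$, and at the left end
$$-\kappa=-p\le\int_I|\partial_xp|\dd x .$$
Integrate this along the arc against ${\rm d}z=\sin\theta\dd s$. The result is $\cos\sqrt\delta-\cos2\sqrt\delta\le\delta$, a contradiction. So there is no such arc.

Since $G$ is connected and unbounded, it lies outside every closed component of $\partial G$. On such a component $\theta$ would increase by $2\pi$ in each period, which we have just excluded. Hence $\partial G$ is a single curve. It is simple and coincides with the wall near both ends, so by the turning tangent theorem we may take $\theta=0$ near both ends. Starting from the left end we get $\theta<2\sqrt\delta$ everywhere. The same argument for the mirror image of $F$ gives $\theta>-2\sqrt\delta$. \qed

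\section{The dissipation of a flat film}

In this section $(F,p)$ is admissible, $|F|\le M_0$, $V=-\nabla p$, and constants may depend on $M_0$. Since $\int_F|\nabla p|\le\sqrt{M_0D}$, Theorem~\ref{flat} applies when $M_0D\le\delta_0^2$. Then $F$ is the subgraph of $h$, and
\begin{equation}\label{slope}
\|h'\|_\infty\le3(M_0D)^{1/4}\le\tfrac14,\qquad\|h\|_\infty^2\le M_0\|h'\|_\infty\le CD^{1/4}.
\end{equation}

A non-negative $C^{1,1}$ function satisfies $h'^2\le2\|h''\|_\infty h$. This justifies the integrations by parts below, which are carried out on each interval of $\{h>0\}$. On that set define
$$\zeta=\frac{h'}{\sqrt h},\qquad\cB[h]=\int h^{3/2}\zeta'^2=\int\Big(\sqrt h\,h''^2+\frac1{12}h^{-3/2}h'^4\Big).$$
The two expressions agree because $\int h^{-1/2}h'^2h''=\frac16\int h^{-3/2}h'^4$. Up to a constant factor, $\cB$ is the dissipation of the entropy $\int h^{3/2}$ used in \cite{CT}.

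\begin{lm}\label{bounds}
Suppose $M_0D\le\delta_0^2$, and put $s=\|h'\|_\infty$. Then
\begin{align}
\Big|\int_FV\cdot(x,-z)-\frac32\int h'^2\Big|&\le Cs^2\int h'^2,\label{vir}\\
-\int_FV\cdot(\zeta,-z\zeta')&\ge(1+s^2)^{-3/2}\,\cB[h],\label{ent}\\
\cB[h]\le CD^{11/16},\qquad2\cE(F)&\le\int h'^2\le CD^{3/8}.\label{apr}
\end{align}
\end{lm}

\pf Let $Y=x$ or $Y=\zeta$. The field $(Y,-zY')$ is bounded in $F$, divergence free and tangent to the wall. Therefore
$$\int_FV\cdot(Y,-zY')=\int\kappa\,(hY)'\dd x,\qquad\kappa=-\Big(\frac{h'}{\sqrt{1+h'^2}}\Big)'=-\frac{h''}{(1+h'^2)^{3/2}} .$$
For $Y=x$ the right side equals $\int\big(2h'^2(1+h'^2)^{-1/2}-\sqrt{1+h'^2}+1\big)$, which gives (\ref{vir}).

For $Y=\zeta$, put $g(a)=\int_0^a\xi^2(1+\xi^2)^{-3/2}\dd\xi$. Then
$$-\int\kappa(h\zeta)'=\int\frac{\sqrt h\,h''^2}{(1+h'^2)^{3/2}}+\int\frac{(g(h'))'}{2\sqrt h}=\int\frac{\sqrt h\,h''^2}{(1+h'^2)^{3/2}}+\frac14\int h^{-3/2}h'g(h').$$
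Since $h'g(h')\ge\frac13(1+s^2)^{-3/2}h'^4$, this gives (\ref{ent}).

By (\ref{ent}) and the Cauchy-Schwarz inequality,
$$\cB^2\le CD\Big(\int h'^2+\|h\|_\infty^{3/2}\cB\Big),\qquad\text{while}\qquad\int h'^2=-\int hh''\le C\|h\|_\infty^{1/4}\cB^{1/2}.$$
Inserting $\|h\|_\infty\le CD^{1/8}$, and recalling that $D$ is bounded, we obtain (\ref{apr}). \qed
\medskip

We can now recover (\ref{two}), up to errors that are small compared with $L^{-2}$. We use the sharp Gagliardo-Nirenberg inequality \cite{DD}. With $b=\sqrt{3/2}$, it states that every Lipschitz $v\ge0$ with compact support and mass $M$ satisfies
\begin{equation}\label{gn}
\frac12\int v'^2-\frac2b\int v^{3/2}\ge-2\Phi^*(M),
\end{equation}
with equality for $v=U_M$. This is a rearrangement of the entropy dissipation inequality for the porous medium equation that is used in \cite{CT,CU}.

\begin{lm}\label{sharp}
For each $\Lambda>0$ there are $L_1$ and $C$ such that, if $L\ge L_1$ and $\cD\le\Lambda$, then $M_0D\le\delta_0^2$ and, with $M=|F|$,
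\begin{align}
\cD-2N&\ge2\big(E-\Phi^*(M)\big)-CL^{-3},\label{A}\\
\cD&\ge6E+2(1-L^{-1})\big(E-\Phi^*(M)\big)-2L^{-1}\alpha-CL^{-3}.\label{B}
\end{align}
\end{lm}

\pf The first assertion holds for large $L_1$, since $D\le\Lambda L^{-8}$. Put $\eps=L^{-2}$. Regard $w=L^4V$ as a function on $F^L$, and now let $\zeta=v'/\sqrt v$. By (\ref{slope}) and (\ref{apr}), $s\le C\eps$, and $\|v\|_\infty$, $\int v'^2$ and $\cB=\cB[v]$ are bounded by $C$. So (\ref{vir}) and (\ref{ent}) become
\begin{equation}\label{resc}
\int_{F^L}w\cdot(x,-\eps z)=\frac32\int v'^2+O(\eps^2),\qquad-\int_{F^L}w\cdot(\zeta,-\eps z\zeta')\ge\cB-C\eps^2 .
\end{equation}
Put
$$J=\int_{F^L}|w-(x,0)|^2=\cD-2N+2\alpha,\qquad Y=x+b\zeta,\qquad\xi=(Y,-\eps zY').$$
We have $\int_{F^L}|\xi_2|^2=\frac13\eps^2\int v^3Y'^2\le C\eps^2$. Hence, by (\ref{resc}),
\begin{align*}
J&\ge-2\int_{F^L}\big(w-(x,0)\big)\cdot\xi-\int_{F^L}|\xi|^2\\
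&\ge-3\int v'^2+2b\cB+\int v\,(x^2-b^2\zeta^2)-C\eps^2=2b\cB-\frac92\int v'^2+2\alpha-C\eps^2 .
\end{align*}
Next, $0\le\int v^{3/2}(b\zeta'+1)^2=b^2\cB-3b\int v'^2+\int v^{3/2}$. Using this, then (\ref{gn}) and $\int v'^2\ge2E$, we find
\begin{equation}\label{J}
J\ge\frac32\int v'^2-\frac2b\int v^{3/2}+2\alpha-C\eps^2\ge2\big(E+\alpha-\Phi^*(M)\big)-C\eps^2 .
\end{equation}
This implies (\ref{A}).

The first relation in (\ref{resc}) gives $N\ge3E-C\eps\sqrt J-C\eps^2$, and so $2N\ge6E-L^{-1}J-CL^{-3}$. Therefore
$$\cD=J+2N-2\alpha\ge(1-L^{-1})J+6E-2\alpha-CL^{-3},$$
and (\ref{B}) follows from (\ref{J}). \qed
\medskip

We shall apply (\ref{B}) to the attached parts of the interpolants $\Omega_r$. For this we must know that a set close to a flat film cannot hide much of its energy in detached drops.

\begin{lm}\label{hide}
Suppose $M_0D\le\delta_0^2$. Let $\Omega=F'\cup B$ be a set of the form described in Lemma~\ref{step}, with thickness $g$. Suppose that for some $\beta\in(0,1]$ and all smooth $\psi$ with compact support,
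$$\Big|\int\psi\,(g-h)\dd x\Big|\le\beta\big(\|\psi\|_\infty+\|\psi'\|_\infty\big).$$
Then $\cE(F')\ge\frac43\cE(F)-\frac13\cE(\Omega)-C\beta^{1/8}$.
\end{lm}

\pf By (\ref{slope}), (\ref{apr}) and H\"older's inequality,
$$\int|(h'^3)'|\le C\|h\|_\infty^{1/2}\cB[h]\le C,\qquad\int|h'|^{8/5}\le C\cB[h]^{2/5}M_0^{3/5}\le C .$$
The first bound gives $\|h'(\cdot+a)-h'\|_3^3\le C|a|$. Interpolating with the second gives $\|h'(\cdot+a)-h'\|_2\le C|a|^{1/7}$.

Let $n=h'/\sqrt{1+h'^2}$, and let $n_a$ be its mollification at scale $a\le1$. Then $|n_a|\le\frac14$ and $\|n_a-n\|_2\le Ca^{1/7}$. At each point, the value $n$ maximizes $n\mapsto nh'-\gamma(n)$. Therefore
$$-\int\big(n_a'h+\gamma(n_a)\big)\ge\cE(F)-Ca^{2/7}.$$
Replacing $h$ by $g$ changes the left side by at most $C\beta a^{-2}$. The contribution of $B$ to $\int n_a'g$ is $\int_{\partial B}n_a\nu_1\dd s$, which is at most $\frac14P(B)$ in absolute value. Lemma~\ref{cal}, applied to $F'$, now gives
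$$\cE(F')+\tfrac14P(B)\ge\cE(F)-Ca^{2/7}-C\beta a^{-2}.$$
Take $a=\beta^{7/16}$ and use $P(B)=\cE(\Omega)-\cE(F')$. \qed

\section{Construction and convergence of flat flows}

From now on $M_0=|F_0|$, and constants may depend on $F_0$ but not on $\tau$. Write
$$\cE_k=\cE(F_k),\qquad m_k=m(F_k),\qquad M_k=|F_k|,\qquad\Delta_k=\cE_{k-1}-\cE_k,\qquad L_k=L(k\tau).$$
For $k\ge1$ let $p_k$ be the pressure on $F_k$ given by Lemma~\ref{step}. Put $V_k=-\nabla p_k$ and $D_k=\int_{F_k}|V_k|^2$. By minimality and the isoperimetric inequality for the deleted drops,
\begin{equation}\label{basic}
\tau^2D_k\le\W^2(\widehat F_k,F_{k-1})\le2\tau\Delta_k,\qquad0\le M_{k-1}-M_k\le\Delta_k^2/4\pi .
\end{equation}
Let $M^\tau=\lim_{k\to\infty}M_k$. Summing the second inequality gives
\begin{equation}\label{mass}
0\le M_k-M^\tau\le\cE_k^2/4\pi .
\end{equation}

\begin{lm}\label{decay}
For all $k\ge0$, $\ \cE_k\le CL_k^{-3}$ and $\int_{F_k}|X|^2\le CL_k^2$.
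\end{lm}

\pf For $k\ge1$, either $M_0D_k>\delta_0^2$ or (\ref{apr}) applies. Since $\cE_k\le\cE_0$, in both cases $D_k\ge c\,\cE_k^{8/3}$. Thus $\cE_{k-1}\ge\cE_k(1+c\tau\cE_k^{5/3})$. It follows that $\cE_k^{-5/3}-\cE_{k-1}^{-5/3}\ge c'\tau$ as long as $\cE_k>0$, which is the first bound.

Deleting drops lowers the second moment. So in step $k$ the square root of $\int|X|^2$ grows by at most $\W(\widehat F_k,F_{k-1})\le\sqrt{2\tau\Delta_k}$. By the Cauchy-Schwarz inequality and the first bound, the sum of these increments over $T<k\tau\le2T$ is at most $CT^{1/5}$ when $T\ge1$. Over $k\tau\le1$ it is at most $C$. Summing over dyadic intervals gives the second bound. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{exist}:} Let $\psi\in C^1_c(\R^2)$. By (\ref{basic}), the variation of $t\mapsto\int_{F^\tau(t)}\psi$ on a bounded interval is bounded uniformly in $\tau$. Helly's theorem and a diagonal argument give a sequence $\tau\to0$ along which the characteristic functions converge weakly for every $t$. The bounds on the energy and the second moment make the convergence strong in $L^1$. So a flat flow exists.

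For any flat flow, (i) follows from (\ref{mass}), Lemma~\ref{decay} and lower semicontinuity. These bounds are uniform in $\tau$, so they also show that $M^\tau\to M_\infty$.

For (ii), put $D^\tau(t)=D_k$ for $(k-1)\tau<t\le k\tau$. Let $D_*(t)$ be its lower limit along the sequence that defines the flow. By (\ref{basic}), Lemma~\ref{decay} and Fatou's lemma,
$$\int_T^\infty D_*\dd t\le CT^{-3/5}.$$
If $M_0D_*(t)<\delta_0^2$, then by (\ref{slope}), $F(t)$ is the subgraph of a function $h$ with Lipschitz constant at most $3(M_0D_*(t))^{1/4}$. The bound on $\cB$ gives $(h^{5/8})'\in L^4$. Hence $h\le C\,{\rm dist}(\cdot,\{h=0\})^{6/5}$, and the contact angle is zero. Chebyshev's inequality completes the proof. \qed
\medskip

The remaining step is a discrete form of (\ref{formal}).

\begin{lm}\label{gron}
Let $y_k=\Phi_{L_k}[F_k]-\Phi^*(M^\tau)$. There are $L_1$ and $C$, and for each $T$ a constant $C_T$, such that whenever $L_k\ge L_1$ and $k\tau\le T$,
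$$\frac{y_k-y_{k-1}}\tau\le L_k^{-5}\Big(-(2-L_k^{-1})\,y_{k-1}+CL_k^{-3}\Big)+C_T\big(\tau+\Delta_k^{1/16}\big).$$
\end{lm}

\pf Write $L=L_k$ and $\Phi^*=\Phi^*(M^\tau)$. Let $\mathcal R$ denote any non-negative quantity bounded by $C_T(\tau+\Delta_k^{1/16})$. Put
$$E=L^3\cE_{k-1},\qquad\alpha=L^{-2}m_{k-1},\qquad\cD=L^8D_k,\qquad N=L^3\int_{F_k}x\,(V_k)_1,$$
and for the interpolants put $\cD_r=L^8r^{-2}\W^2(\Omega_r,F_{k-1})$.

By Lemma~\ref{decay}, $\Phi_L[F_{k-1}]$ and $\Phi_L[F_k]$ are at most a constant $K$. We use Lemma~\ref{sharp} with $\Lambda=28K$. By (\ref{mass}), every area $M\le M_{k-1}$ satisfies
\begin{equation}\label{phim}
\Phi^*(M)\le\Phi^*+CL^{-6}.
\end{equation}

The optimal map from $\widehat F_k$ to $F_{k-1}$ equals $X-\tau V_k$ on $F_k$. So
$$m_{k-1}\ge\frac12\int_{F_k}\big(x-\tau(V_k)_1\big)^2\ge m_k-\tau\int_{F_k}x\,(V_k)_1 .$$
Combining this with (\ref{dg}) and $L'=L^{-4}$, we get
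$$\frac{y_k-y_{k-1}}\tau\le L^{-5}\Theta+\mathcal R,\qquad\Theta=-\frac12\cD+N-\frac1{2\tau}\int_0^\tau\cD_r\dd r+3E-2\alpha .$$
Since $E+\alpha-\Phi^*=y_{k-1}+O(\tau)$, it suffices to prove that
\begin{equation}\label{theta}
\Theta\le-(2-L^{-1})(E+\alpha-\Phi^*)+CL^{-3}+\mathcal R .
\end{equation}

Suppose first that $\cD>\Lambda$. Since $N\le\sqrt{2K\cD}\le\frac14\cD+2K$, we have $\Theta\le-\frac14\cD+5K\le-2K$. This implies (\ref{theta}).

Now suppose that $\cD\le\Lambda$. By (\ref{A}) for $F_k$ and (\ref{phim}),
\begin{equation}\label{half1}
-\tfrac12\cD+N\le-(E-\Phi^*)+CL^{-3}+\mathcal R .
\end{equation}
Let $F_r'$ be the attached part of $\Omega_r$. By (\ref{basic}) and the monotonicity stated before (\ref{dg}), both $\Omega_r$ and $\widehat F_k$ are within Wasserstein distance $\sqrt{2\tau\Delta_k}$ of $F_{k-1}$. Also $|\widehat F_k\setminus F_k|\le\Delta_k^2/4\pi$. So Lemma~\ref{hide} applies to $F_k$ and $\Omega_r$ with $\beta=C\Delta_k^{1/2}$, provided $0<\beta\le1$. Since $\cE(\Omega_r)\le\cE_{k-1}$, it gives
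$$\cE(F_r')\ge\cE_{k-1}-C\Delta_k^{1/16}.$$
If $\beta>1$ this bound is trivial, and if $\beta=0$ it follows by letting $\beta\downarrow0$ in the lemma. We also have $m(F_r')\le m(\Omega_r)\le m_{k-1}+\mathcal R$ and $|F_r'|\le M_{k-1}$.

By Lemma~\ref{step}, $F_r'$ is admissible, with rescaled dissipation at most $\cD_r$. If $\cD_r\le\Lambda$, then (\ref{B}) for $F_r'$ and (\ref{phim}) yield
\begin{equation}\label{half2}
\cD_r\ge6E+2(1-L^{-1})(E-\Phi^*)-2L^{-1}\alpha-CL^{-3}-\mathcal R .
\end{equation}
If $\cD_r>\Lambda$, then (\ref{half2}) also holds, since its right side is at most $8K$. Inserting (\ref{half1}) and (\ref{half2}) into the definition of $\Theta$ gives (\ref{theta}). \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{main}:} The function $\mu=L^2e^{1/L}$ satisfies ${\rm d}\mu/{\rm d}t=L^{-5}(2-L^{-1})\mu$. Put $\mu_k=\mu(k\tau)$. The $y_k$ are bounded, so Lemma~\ref{gron} gives
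$$\mu_ky_k-\mu_{k-1}y_{k-1}\le C\tau L_k^{-6}+C_T\tau\big(\tau+\Delta_k^{1/16}\big)$$
for $L_k\ge L_1$ and $k\tau\le T$. We sum these inequalities. The first terms on the right have a sum bounded independently of $T$, because $\int_0^\infty L^{-6}\dd t=1$. By H\"older's inequality,
$$\sum_{k\tau\le T}\tau\Delta_k^{1/16}\le T^{15/16}(\tau\cE_0)^{1/16},$$
which tends to zero with $\tau$. Using lower semicontinuity and $M^\tau\to M_\infty$, we conclude that for all $t>0$,
$$\Phi_{L(t)}[F(t)]\le\Phi^*(M_\infty)+CL(t)^{-2}\le\Phi^*(M(t))+CL(t)^{-2}.$$
Lemma~\ref{good} now gives all the estimates of the theorem with $U_{M(t)}$ in place of $U_{M_\infty}$. By Theorem~\ref{exist}(i), these two profiles differ by $O(L^{-6})$ in $W^{1,\infty}$, and their supports are uniformly bounded. This completes the proof. \qed

\end{document}
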